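\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Zp}{{\mathbb{Z}_p}}
\newcommand{\Qp}{{\mathbb{Q}_p}}
\newcommand{\Fpb}{{\overline{\mathbb{F}}_p}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title{Representations of small canonical dimension for inner forms of $\GL_n$}
\author{Claude}
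\date{Autonomous unpublished manuscript}

\begin{abstract}
For every central simple algebra of degree $n$ over a $p$-adic field $F$ we construct an admissible unitary Banach space representation of its unit group of canonical dimension $(n-1)[F:\Qp]$. Consequently the lower bound of Ardakov--Wadsley and Ardakov--Johansson is attained by every absolutely simple anisotropic group over $\Qp$. When $F\neq\Qp$ the construction also gives irreducible supersingular representations of $\GL_n(F)$ of the same dimension.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about how small an infinite dimensional $p$-adic representation of an anisotropic group can be. Let $p$ be a prime, $E/\Qp$ a finite extension and $H$ a compact $p$-adic analytic group. By \cite{ST}, an admissible $E$-Banach space representation $\Pi$ of $H$ is dual to a finitely generated module $M$ over the Iwasawa algebra $EH$. Its size is measured by the canonical (or Gelfand--Kirillov) dimension $d(\Pi)=d_{EH}(M)$, which vanishes exactly when $\Pi$ is finite dimensional. The same invariant is defined for admissible smooth representations in characteristic $p$, and for non-compact groups by restriction to a compact open subgroup.

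Suppose that the Lie algebra of $H$ is semisimple and that $p$ is odd and very good for it. Then $d(\Pi)$ is either zero or at least half the dimension of the smallest non-zero coadjoint orbit. This is due to Ardakov and Wadsley \cite[Theorem A]{AW} for split Lie algebras and to Ardakov and Johansson \cite[Theorem 1]{AJ} in general. In type $A_{n-1}$ the bound is $n-1$, and for $\SL_n(\Zp)$ it is attained by the continuous functions on $\mathbb{P}^{n-1}(\Qp)$. An anisotropic group has no proper parabolic subgroups, so it has no example of this kind, and it is natural to ask whether its representations are forced to be larger. We show that they are not.

\begin{thm}\label{thm:main}
Let $F/\Qp$ be a finite extension and let $D$ be a central simple $F$-algebra of degree $n\geq2$. Then $D^\times$ has an admissible unitary Banach space representation $\Pi$ over a finite extension of $\Qp$, with a central character, such that
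\[
d(\Pi)=(n-1)[F:\Qp],
\]
both for $D^\times$ and for $\SL_1(D)$. In particular, if $F=\Qp$, $p\nmid 2n$ and $H$ is a compact open subgroup of $\SL_1(D)$, then the smallest non-zero canonical dimension of a finitely generated $EH$-module is exactly $n-1$.
\end{thm}

By a theorem of Kneser, every absolutely simple anisotropic group over $\Qp$ is isogenous to $\SL_1(D)$ for a division algebra $D$, so all of these groups are covered. The existence statement needs no hypothesis on $p$, on $F$ or on the Hasse invariant. We do not claim that $\Pi$ is irreducible.

Earlier examples concern quaternion algebras. Over $\Qp$, representations of dimension one were obtained from Scholze's functor \cite{Sc1} and from automorphic forms by Pa\v{s}k\=unas \cite{Pa}, Dospinescu--Pa\v{s}k\=unas--Schraen \cite{DPS} and Hu--Wang \cite{HW}. For $n=2$, odd $p$ and general $F$, Sorgdrager \cite{So} and Zhao \cite{Zh} showed that an infinite dimensional admissible Banach space representation with an infinitesimal character has dimension $[F:\Qp]$. For general $n$ and invariant $1/n$, Hansen and Mann \cite[Theorem 1.5]{HM} proved that Scholze's functor raises dimensions by at most $2n-2$. We know of no earlier example of dimension $n-1$ for a division algebra of degree $n\geq3$.

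The construction is local and explicit. We let $D$ act up to isogeny on a $p$-divisible formal group $X$ of height $n[F:\Qp]$ over a finite field. Its coordinate ring is a power series ring in $r=\dim X$ variables, and $D^\times$ acts on the top local cohomology $V$ of the perfection of this ring. The space $V$ has the monomials $x_1^{-a_1}\cdots x_r^{-a_r}$, with $a_i\in\Z[1/p]_{>0}$, as a basis. Our representation is cut out of a Witt vector lift of $V/([p]-1)V$. The main point is that this quotient is admissible already for the units of a maximal subfield $K\subseteq D$. Once the centre has been fixed, this torus has dimension $(n-1)[F:\Qp]$, and a suitable choice of uniform subgroup of $D^\times$ shows that the canonical dimension can be computed on the torus.

When $r=1$, admissibility for the torus amounts to the classical finite generation of the local units in a Lubin--Tate tower (see \cite{Wi}). Other Hasse invariants require $r>1$. We then use Fargues's theorem \cite{Fa} that the punctured universal cover of $X$, modulo $K^\times$, is the $r$-th symmetric power of the corresponding space for $r=1$.

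The construction has something to say about the split algebra as well.

\begin{thm}\label{thm:main2}
Let $F\neq\Qp$ be a finite extension of $\Qp$ and let $n\geq2$. Then $\GL_n(F)$ has an irreducible admissible supersingular representation over $\Fpb$ of canonical dimension $(n-1)[F:\Qp]$.
\end{thm}

Here $X$ is the $n$-th power of a Lubin--Tate group, and any irreducible quotient of the representation generated by the class of $1/x_1\cdots x_n$ will do. Supersingular representations were known to exist (see \cite{BP} and \cite{HKV}), so the content of Theorem \ref{thm:main2} lies in the dimension. For $n\geq3$ it is smaller than the dimension $\frac12n(n-1)[F:\Qp]$ of the flag variety. This cannot happen with complex coefficients, because supercuspidal representations of $\GL_n(F)$ are then generic \cite{GK}.

The paper is arranged as follows. Section \ref{sec:local} defines $V$ and proves the admissibility statement. Section \ref{sec:banach} compares canonical dimensions over a group and a closed subgroup, carries out the lift to characteristic zero and proves Theorem \ref{thm:main}. Theorem \ref{thm:main2} is proved in Section \ref{sec:ss}.

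\section{Local Cohomology and Symmetric Powers}\label{sec:local}

Let $k$ be a subfield of $\Fpb$ and let $X$ be a connected $p$-divisible group over $k$ of dimension $r\geq1$ and height $h$. Write $A=k[[x_1,\dots,x_r]]$ for its coordinate ring, $\m$ for the maximal ideal, $A_\infty$ for the perfection of $A$, and $\End^0(X)=\End(X)[1/p]$. An isogeny $X\to X$ has infinitesimal kernel and so divides a power of Frobenius. It therefore induces a $k$-linear automorphism of $A_\infty$. In this way $\End^0(X)^\times$ acts by pullback on $A_\infty$, and on
\[
V:=H^r_\m(A_\infty)=\bigoplus_{a\in\Z[1/p]_{>0}^r}k\,x^{-a}.
\]
The other local cohomology groups of $A_\infty$ vanish. The monomials with $a\in\Z^r_{>0}$ span $V_0:=H^r_\m(A)$. We use the same letter for an isogeny and its pullback, and write $[p]$ for multiplication by $p$ on $X$.

Classes in top local cohomology are written as fractions $[b/y]$, where $y=(y_1,\dots,y_r)$ is a system of parameters. If $y'=yN$ is another system, then $[b/y]=[b\det N/y']$. This has the following consequence for an automorphism $g$ of the local ring in question:
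\begin{equation}\label{eq:fix}
\text{if $g(b)\equiv b \bmod (y)$ and $g(y_i)\equiv y_i \bmod (y)^2$ for all $i$, then $g$ fixes $[b/y]$.}
\end{equation}
We call an isogeny $z\in\End(X)$ \emph{contracting} if $z(\m)\subseteq\m^2$; for example, $[p]$ is contracting. For such $z$ we put
\[
\pi(X,z)=V/(z-1)V.
\]

\begin{lem}\label{lem:basic}
1) If $z$ is contracting, then $z-1$ is injective on $V$.

2) $V$ is a smooth representation of $\End^0(X)^\times$.

3) For $j\geq1$, the vectors of $\pi(X,[p])$ fixed by $1+p^{j+1}\End(X)$ form a space of dimension at least $p^{jh}-p^{(j-1)h}$.
\end{lem}

\begin{proof}
1) For $j\in\Z$ let $I_j=z^j(\m)A_\infty$, so that $I_{j+1}\subseteq I_j^2$. Every element of $V$ is killed by some $I_j$. If $b$ is in the maximal ideal of $A_\infty$, then $b^{p^s}\in\m$ for some $s$. Hence $z^j(b)^{p^s}\in\m^{2^j}$, and $z^j(b)\in I_0$ for large $j$. So the union of the $I_j$ is the maximal ideal of $A_\infty$, which kills no non-zero element of $V$. For $v\neq0$ there is therefore a least $j=\deg v$ with $I_jv=0$. Since $\deg zv=\deg v+1$, the element $(z-1)v$ is non-zero and has degree $\deg v+1$.

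2) Take $z=[p]$. For $j\geq0$ let $V_0[j]\subseteq V_0$ be the subspace killed by $[p^j](\m)$. It consists of the fractions $[b/y]$ with $b\in A$ and $y_i=[p^j](x_i)$, and its dimension is $\dim_kA/(y)=p^{jh}$. An element of $1+p^{j+1}\End(X)$ is the identity on $X[p^{j+1}]$, hence on $A/(y)^2$, so it fixes $V_0[j]$ by \eqref{eq:fix}. Now $[p]$ is central and factors through Frobenius, so $V$ is the increasing union of the spaces $[p]^{-l}V_0$, and is smooth.

3) Suppose that $v=([p]-1)w$ lies in $V_0[j]$. If $w\in[p]^{-l}V_0$ with $l\geq1$, then $w=[p]w-v\in[p]^{1-l}V_0$. Hence $w\in V_0$, and the degree computation in 1) gives $w\in V_0[j-1]$. So the kernel of $V_0[j]\to\pi(X,[p])$ has dimension at most $p^{(j-1)h}$.
\end{proof}

For the rest of this section we assume that $\End^0(X)$ contains a field $K$ with $[K:\Qp]=h$. We will prove that $\pi(X,z)$ is admissible for $\cO_K^\times$ whenever $z\in K$ is contracting. This can be checked after extending $k$, so we take $k=\Fpb$.

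We work with v-sheaves on perfectoid spaces over $k$, and $H^i(T)$ means $H^i(T,\cO)$. Recall that $\cO$ is a v-sheaf and has no higher cohomology on affinoid perfectoid spaces \cite[Theorem 8.7, Proposition 8.8]{Sc2}. We say that $T$ is \emph{cohomologically finite} if every $H^i(T)$ is finite dimensional over $k$. We say that $T$ \emph{satisfies} (C) if, for every profinite set $S$, the natural maps
\[
C(S,k)\otimes_kH^i(T)\longrightarrow H^i(T\times\underline S)
\]
are bijective; here $C(S,k)$ is the ring of locally constant functions. If $T$ satisfies (C) and $T\to T/\Gamma$ is a torsor under a profinite group $\Gamma$, then each $H^i(T)$ is a smooth representation of $\Gamma$, and the \v{C}ech spectral sequence of the cover reads
\begin{equation}\label{eq:HS}
E_2^{ab}=H^a(\Gamma,H^b(T))\Longrightarrow H^{a+b}(T/\Gamma).
\end{equation}

Fix a uniformiser $\varpi_K$ of $K$ and let $Q$ be the order of the residue field. For $d\geq1$ let $Y_d$ be the v-sheaf of fibrewise non-zero sections of the line bundle $\cO(d)$ on the Fargues--Fontaine curve of $K$. We need three facts.

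\begin{itemize}
\item[(a)] $Y_1=\Spa k((t^{1/p^\infty}))$, where $\varpi_K$ acts by $t\mapsto t^Q$ and $\cO_K^\times$ acts through the Lubin--Tate group of $\varpi_K$ \cite[\S2.3]{Fa}.
\item[(b)] $Y_d\to\Div^d:=Y_d/K^\times$ is a $K^\times$-torsor, and the multiplication map $Y_1^d\to Y_d$ induces an isomorphism of sheaves $(\Div^1)^d/\mathfrak S_d\cong\Div^d$ (\cite[\S2]{Fa}, \cite[Proposition II.3.6]{FS}).
\item[(c)] Let $\widehat A$ be the $\m$-adic completion of $A_\infty$, and let $Y$ be the complement of the point $x_1=\dots=x_r=0$ in $\Spa(\widehat A,\widehat A)$. Then $Y\cong Y_r$, equivariantly for $K^\times$.
\end{itemize}

For (c), note that $\widehat A$ represents the universal cover of $X$. By \cite[Theorem A]{SW1}, in the form of \cite[Theorem 15.2.3]{SW2}, the universal cover is functorially the sheaf of sections of the vector bundle of rank $h$ and degree $r$ attached to the isocrystal of $X$. Since $[K:\Qp]=h$, this isocrystal comes from an isocrystal of rank one relative to $K$. So the bundle is the direct image of a line bundle on the curve of $K$, and the Dieudonn\'e--Manin classification identifies that line bundle with $\cO(r)$. Compare \cite[Proposition II.2.5]{FS}.

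\begin{lem}\label{lem:Y}
Let $z\in K$ be a contracting isogeny and put $T=Y/z^\Z$. Then $T$ satisfies \textup{(C)}, $H^i(T)$ is finite dimensional for $i<r$, and there is a $K^\times$-equivariant surjection $H^r(T)\to\pi(X,z)$.
\end{lem}

\begin{proof}
Cover $Y$ by the perfectoid polydiscs $U_i=\{|x_j|\leq|x_i|\neq0\text{ for all }j\}$. For a non-empty $I\subseteq\{1,\dots,r\}$, the functions on $\bigcap_{i\in I}U_i$ are the series $\sum c_ax^a$ over $a\in\Z[1/p]^r$, with $a_j\geq0$ for $j\notin I$, that have finitely many terms below any given total degree. For $I=\emptyset$ this describes $\widehat A$. The \v{C}ech complex, augmented by $\widehat A$, is thus a completed direct sum of complexes indexed by $a$. The summand indexed by $a$ is split exact unless all $a_j$ are negative, in which case it is a single copy of $k$ in the top degree. The latter exponents have negative total degree, so only finite sums of them occur. We obtain a triangle
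\[
\widehat A\longrightarrow R\Gamma(Y,\cO)\longrightarrow V[1-r].
\]
It is equivariant, because the identification with $V$ is induced by the canonical map of ringed spaces from $Y$ to the punctured spectrum of $A_\infty$.

Now take the cohomology of $z^\Z$. A series without constant term has positive order, and $z$ at least doubles the order. So $z-1$ is bijective on such series, and $\widehat A$ contributes one copy of $k$ in each of the degrees $0$ and $1$. By Lemma \ref{lem:basic}(1), $V[1-r]$ contributes $\pi(X,z)$ in degree $r$ and nothing else. This proves the last two assertions. Multiplying by $\underline S$ replaces the coefficient field $k$ by $C(S,k)$ throughout, which gives (C).
\end{proof}

The next lemma contains a K\"unneth formula of the type that occurs in the theory of multivariable $(\varphi,\Gamma)$-modules (\cite{PZ}, \cite{CKZ}). We give a direct proof.

\begin{lem}\label{lem:kunneth}
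Let $\Gamma\subseteq\cO_K^\times$ be an open subgroup, let $m\geq1$ and put $N=\Gamma\times\varpi_K^{m\Z}$. Then $(Y_1/N)^j$ is cohomologically finite for every $j\geq1$.
\end{lem}

\begin{proof}
Put $\varphi=\varpi_K^m$ and $T=Y_1/\varphi^\Z$. The space $Y_1^j$ has coordinates $t_1,\dots,t_j$ and is the increasing union of the affinoid perfectoid spaces
\[
\{\,|t_i|^{p^s}\leq|t_{i'}|\text{ for all }i,i'\,\},\qquad s\geq1.
\]
The monomials span a dense subspace of the functions on each of these, so $Y_1^j$ has no higher cohomology by the Mittag-Leffler theorem. Its ring of functions $R$ consists of the series $\sum c_at^a$ over $a\in\Z[1/p]^j$ such that, for each $w\in\mathbb R^j_{>0}$ and each bound $B$, only finitely many terms have $\langle a,w\rangle\leq B$. The cohomology of $T^j$ is that of the Koszul complex of $\varphi_1-1,\dots,\varphi_j-1$ on $R$, where $\varphi_i$ multiplies the exponent $a_i$ by $Q^m$.

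Decompose $R=\bigoplus_IR_I$ according to the set $I=\{i:a_i>0\}$. Each summand is stable under all the $\varphi_i$. If $i\in I$, then $\varphi_i^l$ raises the $w$-weight of each monomial of $R_I$, and this weight tends to infinity with $l$. So $-\sum_{l\geq0}\varphi_i^l$ converges on $R_I$ and inverts $\varphi_i-1$. Only $R_\emptyset$ contributes to the cohomology, and its elements are finite sums:
\[
R_\emptyset=P^{\otimes j},\qquad P=\bigoplus_{a\in\Z[1/p]_{\geq0}}k\,t^{-a}.
\]
It follows that the external product $H^*(T)^{\otimes j}\to H^*(T^j)$, which is $\Gamma^j$-equivariant, is an isomorphism. The same computation over $C(S,k)$ shows that $T^j$ satisfies (C).

We claim that $H^0(T)=k$ and $H^1(T)=P/(\varphi-1)P$ are admissible for $\Gamma$. Let $K_m/K$ be the unramified extension of degree $m$, with residue field $k_m$, and let $L=k_m((t^{1/p^\infty}))$. On $L$ the operator $\varphi$ is the $Q^m$-th power map. Writing $G_L$ for the absolute Galois group, Artin--Schreier theory gives
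\[
H^1(T)=k\otimes_{k_m}L/(\varphi-1)L=k\otimes_{k_m}H^1(G_L,k_m).
\]
Now $L$, with its action of $\cO_K^\times$, is the tilt of the completed compositum of $K_m$ with the Lubin--Tate tower of $\varpi_K$. If $\Gamma'\subseteq\Gamma$ is open and $K'$ is the corresponding finite layer over $K_m$, we therefore have an exact sequence
\[
H^1(G_{K'},k_m)\longrightarrow H^1(G_L,k_m)^{\Gamma'}\longrightarrow H^2(\Gamma',k_m).
\]
Both outer terms are finite, which proves the claim.

So each $H^b(T^j)$ is an admissible representation of the compact $p$-adic analytic group $\Gamma^j$. Such representations have finite dimensional cohomology, and \eqref{eq:HS} finishes the proof.
\end{proof}

To pass to symmetric powers we use a formal observation.

\begin{lem}\label{lem:quotient}
Let a finite group $\Sigma$ act on a v-sheaf $Z$. Suppose that the fixed subsheaf $Z^{\Sigma'}$ is cohomologically finite for every subgroup $\Sigma'\subseteq\Sigma$. Then the quotient sheaf $Z/\Sigma$ is cohomologically finite.
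\end{lem}

\begin{proof}
The term $Z_a\subseteq Z^{a+1}$ of the \v{C}ech nerve of $Z\to Z/\Sigma$ is the union, as a sheaf, of the finitely many graphs $\{(y,s_1y,\dots,s_ay)\}$ with $s_i\in\Sigma$. Any intersection of graphs is isomorphic to some $Z^{\Sigma'}$. For subsheaves $T,T'$ of a sheaf, the sequence of free abelian sheaves
\[
0\to\Z[T\cap T']\to\Z[T]\oplus\Z[T']\to\Z[T\cup T']\to0
\]
is exact, and gives a Mayer--Vietoris sequence. By induction on the number of subsheaves in the union, $Z_a$ is cohomologically finite. Now use the first quadrant spectral sequence $H^b(Z_a)\Rightarrow H^{a+b}(Z/\Sigma)$.
\end{proof}

\begin{prop}\label{prop:adm}
Let $X$ be a connected $p$-divisible group of height $h$ over a subfield of $\Fpb$, let $K\subseteq\End^0(X)$ be a field of degree $h$ over $\Qp$, and let $z\in K$ be a contracting isogeny. Then $\pi(X,z)$ is an admissible representation of $\cO_K^\times$.
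\end{prop}

\begin{proof}
We first show that $Y_r/N$ is cohomologically finite for every open subgroup $N\subseteq K^\times$ of finite index. By the Hochschild--Serre spectral sequence for a finite group we may shrink $N$, so we assume that it is as in Lemma \ref{lem:kunneth}. Put $\Delta=K^\times/N$, let $\Delta_0$ be the kernel of the product map $\Delta^r\to\Delta$, and let $\Sigma=\Delta_0\rtimes\mathfrak S_r$ act on $Z=(Y_1/N)^r$. Multiplication induces a $\Delta$-equivariant map
\[
Z/\Sigma\longrightarrow Y_r/N.
\]
By (b), $\Delta$ acts freely on the target and the map becomes an isomorphism after dividing by $\Delta$. Hence it is an isomorphism.

Let $\Sigma'\subseteq\Sigma$ have $j$ orbits on $\{1,\dots,r\}$, and choose one index from each orbit. The stabiliser of a chosen index acts on the corresponding factor $Y_1/N$ through a subgroup of $\Delta$, and $\Delta$ acts freely on this factor. If one of these subgroups is non-trivial, then $Z^{\Sigma'}$ is empty. Otherwise projection to the chosen factors identifies $Z^{\Sigma'}$ with $(Y_1/N)^j$. Lemmas \ref{lem:kunneth} and \ref{lem:quotient} now show that $Y_r/N$ is cohomologically finite.

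Let $\Gamma\subseteq\cO_K^\times$ be open and consider \eqref{eq:HS} for $T=Y/z^\Z$. By (c) and what we have just proved, the abutment is finite dimensional in each degree. By Lemma \ref{lem:Y}, so are the terms $E_2^{ab}$ with $b<r$. Hence $E_2^{0r}=H^r(T)^\Gamma$ is finite dimensional. Thus $H^r(T)$ is admissible. Since Iwasawa algebras are Noetherian, so is its quotient $\pi(X,z)$.
\end{proof}

\section{Canonical Dimensions for Banach space representations}\label{sec:banach}

We begin with notation. For a compact $p$-adic analytic group $H$ and a coefficient ring $R$ we write $RH$ for the Iwasawa algebra. If $R$ is a field, either finite over $\Qp$ or of characteristic $p$, and $M$ is a non-zero finitely generated $RH$-module, then
\[
d_{RH}(M)=\dim H-j(M),\qquad j(M)=\min\{i:\Ext^i_{RH}(M,RH)\neq0\}.
\]
This does not change on passing to an open subgroup \cite[Lemma 5.4]{AB1}. If $H$ is uniform and $k$ has characteristic $p$, then the graded ring of $kH$ for its maximal ideal $\m_H$ is a commutative polynomial ring, and $d_{kH}(M)$ is the Krull dimension of $\gr M$ (see \cite[\S5]{AB2}). In other words, it is the degree of growth of $\dim_kM/\m_H^iM$.

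Let $k$ be finite, $W=W(k)$ and $E=W[1/p]$. For a $p$-torsion-free finitely generated $WH$-module $M$ we have the standard equality
\begin{equation}\label{eq:modp}
d_{EH}(M[1/p])=d_{kH}(M/pM).
\end{equation}
Indeed, take $H$ uniform and let $j$ be the grade of $M$ over the Auslander regular ring $WH$. The grade of $M/pM$ over $kH$ is at least $j$ by \cite[Theorem 4.3]{Le} and Rees's lemma. The long exact sequence then shows that $\Ext^j_{WH}(M,WH)$ is $p$-torsion-free and that its reduction modulo $p$ embeds in $\Ext^j_{kH}(M/pM,kH)$. So both $M[1/p]$ and $M/pM$ have grade $j$.

The following comparison is proved in \cite{Zh} for a ramified torus in a form of $\SL_2$, under a hypothesis on $\gr M$. No such hypothesis is needed if one chooses the open subgroup to suit the module.

\begin{lem}\label{lem:restrict}
Let $k$ be a field of characteristic $p$, let $\Gamma$ be a closed subgroup of $H$, and let $M$ be a finitely generated $kH$-module which is also finitely generated over $k\Gamma$. Then $d_{kH}(M)=d_{k\Gamma}(M)$.
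\end{lem}

\begin{proof}
After passing to open subgroups we may assume that $H$ and $\Gamma$ are uniform. The subspaces $\m_\Gamma^iM$ are closed and of finite codimension in $M$, hence open. So there is an $a$ such that
\[
(g-1)M\subseteq\m_\Gamma^2M\qquad\text{for all }g\in H^{p^a}.
\]
Put $H'=\Gamma H^{p^a}$. Let $\epsilon=1$ if $p$ is odd and $\epsilon=2$ if $p=2$. Then
\[
[H',H']\subseteq[\Gamma,\Gamma]\,[H,H^{p^a}]\subseteq\Gamma^{p^\epsilon}H^{p^{a+\epsilon}}.
\]
So the open subgroup $H'$ is powerful and torsion-free, hence uniform \cite[Theorem 4.5]{DDMS}.

The commutative ring $\gr kH'$ is generated by the degree one symbols of the elements $\gamma-1$ and $g-1$, where $\gamma\in\Gamma$ and $g\in H^{p^a}$. The symbols of the second kind kill the degree zero part of $\gr M$, which generates $\gr M$. So they kill all of $\gr M$. This means that $\m_{H'}^iM=\m_\Gamma^iM+\m_{H'}^{i+1}M$ for all $i$. Iterating, and using that $\m_\Gamma^iM$ is open, we get $\m_{H'}^iM=\m_\Gamma^iM$. The two Hilbert functions are therefore equal.
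\end{proof}

\begin{lem}\label{lem:lift}
Let $X$ be a connected $p$-divisible group over a finite field $k$. There is a $p$-adically complete torsion-free $W$-module $\Pi^\circ$ with an action of $\End^0(X)^\times$, such that each $\Pi^\circ/p^m$ is smooth and $\Pi^\circ/p\cong\pi(X,[p])$.
\end{lem}

\begin{proof}
Let $V^{(m)}$ be the $r$-th local cohomology group of the ring of truncated Witt vectors $W_m(A_\infty)$ at its closed point. It is computed by the \v{C}ech complex on the Teichm\"uller lifts $\tilde x_i$ of the $x_i$, and $\End^0(X)^\times$ acts on it $W$-linearly. The graded pieces of $W_m(A_\infty)$ for the $p$-adic filtration are copies of $A_\infty$, whose local cohomology is concentrated in degree $r$. Hence $V^{(m)}$ is flat over $W/p^m$, and $V^{(m+1)}/p^m=V^{(m)}$. By Lemma \ref{lem:basic}(1), $[p]-1$ is injective on $V^{(1)}=V$. So the modules $V^{(m)}/([p]-1)V^{(m)}$ have the same two properties. We let $\Pi^\circ$ be their inverse limit.

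It remains to see that $V^{(m)}$ is smooth. Any class has the form $[b/y]$ with $b\in W_m(A_\infty)$ and $y_i=\tilde x_i^{\,l}$ for some $l$. As $g$ tends to $1$, the Witt coordinates of $g(b)$ and $g(y_i)$ tend $\m$-adically to those of $b$ and $y_i$. Since $A_\infty$ is perfect, the topology of coordinatewise convergence on $W_m(A_\infty)$ is the $(y)$-adic topology. So \eqref{eq:fix} applies for all $g$ close to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $f=[F:\Qp]$ and $h=nf$. For $1\leq r\leq n$ let $X$ be an isoclinic $p$-divisible group of dimension $r$ and height $h$. It is connected, and we may take it to be defined, together with all its endomorphisms, over a finite field $k$. The algebra $\End^0(X)$ is central simple of degree $h$ over $\Qp$, with invariant $r/h$ for a suitable sign convention. It contains a copy of $F$. The centraliser of this copy is central simple of degree $n$ over $F$, with invariant $fr/h=r/n$. We choose $r$ so that the centraliser is $D^{\mathrm{op}}$. Then pullback gives a left action of $D^\times$ on $\pi=\pi(X,[p])$ and on the module $\Pi^\circ$ of Lemma \ref{lem:lift}.

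Let $K\subseteq D$ be a field of degree $n$ over $F$. Choose $a\geq2$ with $p^a\cO_K\subseteq p\End(X)$, and put
\[
\Gamma=1+p^a\cO_K\cong\mathbb Z_p^h,\qquad Z_1=1+p^a\cO_F,\qquad\text{so that }\Gamma/Z_1\cong\mathbb Z_p^{h-f}.
\]
Let $H\subseteq D^\times$ be a compact open subgroup containing $\Gamma$. The compact $WH$-module $M=\Hom_W(\Pi^\circ,W)$ is $p$-torsion-free, and $M/pM$ is the dual of $\pi$. By Proposition \ref{prop:adm} and Nakayama's Lemma, $M$ is finitely generated over $W\Gamma$. In particular $\Pi^\circ[1/p]$ is an admissible unitary representation of $D^\times$.

The $\Gamma^{p^j}$-coinvariants of a finitely generated torsion $k\Gamma$-module have dimension $O(p^{j(h-1)})$. Since $\Gamma^{p^j}\subseteq1+p^{j+1}\End(X)$, Lemma \ref{lem:basic}(3) shows that $M/pM$ has positive rank over $k\Gamma$. Localising at the prime $(p)$, we see that a $p$-torsion-free module has the same rank as its reduction. So $M$ has positive rank, and hence full support, over the commutative domain $W\Gamma$. Its coinvariants $M_{Z_1}$ then have full support, and hence positive rank, over $W(\Gamma/Z_1)$.

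Let $M'$ be the quotient of $M_{Z_1}$ by its $p$-power torsion. Then $M'/pM'$ has positive rank over $k(\Gamma/Z_1)$. By \eqref{eq:modp} and Lemma \ref{lem:restrict},
\[
d_{EH}(M'[1/p])=d_{kH}(M'/pM')=d_{k\Gamma}(M'/pM')=h-f=(n-1)f.
\]
The subgroup $Z_1\cdot(H\cap\SL_1(D))$ is open in $H$. So $M'$ is finitely generated over the Iwasawa algebra of $H\cap\SL_1(D)$, and the same two results show that its dimension over that group is also $(n-1)f$.

Now $M'[1/p]$ is dual to the closed $D^\times$-subrepresentation $\Pi^\circ[1/p]^{Z_1}$. The centre acts on it through the finite group $F^\times/p^\Z Z_1$. After a finite extension of scalars it is therefore a direct sum of representations with central characters, and we take for $\Pi$ a summand of maximal dimension.

Finally let $F=\Qp$ and $p\nmid2n$, so that $p$ is odd and very good in type $A_{n-1}$. The smallest non-zero coadjoint orbit of $\SL_n(\mathbb C)$ has dimension $2n-2$, so \cite[Theorem 1]{AJ} says that every non-zero canonical dimension is at least $n-1$. Restricting the scalars of $\Pi$ to $\Qp$ and extending them again shows that this value is attained over every coefficient field.
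\end{proof}

\begin{rem}
For the quaternion division algebra over $\Qp$, the group $X$ has dimension one and height two, and the proof shows that $\pi^{Z_1}$ has canonical dimension one. Dividing its dual by the largest finite dimensional submodule gives an admissible representation of $D^\times$ of dimension one which has no non-zero finite dimensional quotient over any open subgroup. An explicit construction of such representations is asked for in \cite[\S1.4]{HM}.
\end{rem}

\section{Canonical dimensions for supersingular representations}\label{sec:ss}

In this section $k=\Fpb$ and $G=\GL_n(F)$. Let $\varpi$ be a uniformiser of $F$ and let $\mathbb F_q\subseteq k$ be the residue field. We use the Lubin--Tate formal $\cO_F$-module $\mathcal F$ with logarithm $\sum_{i\geq0}x^{q^i}/\varpi^i$ (see \cite[\S13]{GH}). It satisfies $[\varpi](x)\equiv x^q\bmod\varpi$ and $[\zeta](x)=\zeta x$ for $\zeta^{q-1}=1$. All terms of its group law have degree congruent to $1$ modulo $q-1$, and
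\begin{equation}\label{eq:law}
\mathcal F(x,y)=x+y-\sum_{j=1}^{q-1}\frac1\varpi\binom qjx^{q-j}y^j+(\text{terms of degree}\geq2q-1).
\end{equation}

Let $X=\mathcal F_k^n$, which has dimension $n$ and height $n[F:\Qp]$. We regard its points as row vectors, so that $G$ acts on the left on $V$ by $(gb)(x)=b(xg)$. The scalar $\varpi$ is contracting, and it permutes the monomial basis of $V$ freely by $x^{-a}\mapsto x^{-qa}$. Let $\omega:F^\times\to k^\times$ be the character given by reduction on $\cO_F^\times$ and by $\omega(\varpi)=1$. Put
\[
\pi=\pi(X,\varpi)\otimes(\omega\circ\det),
\]
and let $v\in\pi$ be the class of $1/x_1\cdots x_n$, which is non-zero. The transformation rule for fractions shows that $\GL_n(\cO_F)$ acts on $1/x_1\cdots x_n$ through $\omega^{-1}\circ\det$. So $v$ is fixed by $F^\times\GL_n(\cO_F)$, and for a lattice $L=g\cO_F^n$ we may define $v_L=gv$.

\begin{lem}\label{lem:relation}
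Assume that $F\neq\Qp$.

1) If $L''\subseteq L'$ are lattices with $L'/L''\cong(\cO_F/\varpi)^2$, then the sum of the $v_L$ over the $q+1$ lattices $L''\subsetneq L\subsetneq L'$ is zero.

2) For $1\leq i\leq n-1$, the sum $T_iv$ of the $v_L$ over the lattices $\varpi\cO_F^n\subseteq L\subseteq\cO_F^n$ of colength $i$ is zero.
\end{lem}

\begin{proof}
1) By translation we may assume that $L'=\cO_F^n$ and $L''=\diag(\varpi,\varpi,1,\dots,1)L'$. The variables $x_3,\dots,x_n$ then play no role, so we omit them and write $x,y$ for $x_1,x_2$. The intermediate lattices are represented by the substitutions
\[
(x,y)\mapsto(x^q,y)\qquad\text{and}\qquad(x,y)\mapsto(\mathcal F(x,\beta y),y^q),\quad\beta\in\mathbb F_q,
\]
whose matrices all have determinant $\varpi$. So the sum in question is the class of
\[
\frac1{x^qy}+\frac1{y^q}\sum_{\beta\in\mathbb F_q}\frac1{\mathcal F(x,\beta y)},
\]
where $1/\mathcal F$ is expanded in $k((x))[y]/(y^q)$, and terms with a non-negative power of $x$ vanish. For $0\leq i\leq q-1$ the sum $\sum_\beta\beta^i$ is $-1$ if $i=q-1$ and $0$ otherwise. So we must show that the coefficient of $y^{q-1}$ in $1/\mathcal F(x,y)$ is congruent to $x^{-q}$ modulo $k[[x]]$.

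By \eqref{eq:law},
\[
\frac1{\mathcal F(x,y)}=\frac1{x+y}+\frac1{(x+y)^2}\sum_{j=1}^{q-1}\frac1\varpi\binom qjx^{q-j}y^j+(\text{terms of degree}\geq2q-3).
\]
The first term contributes $(-1)^{q-1}x^{-q}=x^{-q}$, and the last ones contribute an element of $k[[x]]$. The middle term contributes $x^{-1}$ times the reduction of
\[
\sum_{j=1}^{q-1}(-1)^{q-1-j}\,\frac{q-j}\varpi\binom qj=\frac q\varpi\sum_{j=1}^{q-1}(-1)^{q-1-j}\binom{q-1}j.
\]
The $\varpi$-adic valuation of $q$ is $[F:\Qp]>1$, so this reduction is zero.

2) Add the relations of 1) over all pairs $\varpi\cO_F^n\subseteq L''\subseteq L'\subseteq\cO_F^n$ of colengths $i+1$ and $i-1$. Each lattice of colength $i$ is counted $(1+q+\dots+q^{i-1})(1+q+\dots+q^{n-i-1})$ times, and this number is $1$ modulo $p$.
\end{proof}

For the lower bound on the dimension we use a special case of Chai's rigidity theorem \cite[Theorem 4.3]{Ch}. Let $U_0$ be a lattice in a representation of a connected reductive group over $\Qp$ which has no trivial subquotient. Then every prime ideal of $kU_0$ that is stable under an open subgroup is the kernel of $kU_0\to k(U_0/U')$ for some saturated sublattice $U'$. For $n=2$, the last step of the following proof is the faithfulness theorem of Hu, Morra and Schraen \cite{HMS}.

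\begin{lem}\label{lem:faithful}
Let $K\subseteq M_n(F)$ be a field of degree $n$ over $F$. Let $\tau$ be a smooth representation of $G$ over $k$ with trivial central character, which is admissible for $\cO_K^\times$ and on which $\SL_n(F)$ acts non-trivially. Then $d(\tau)=(n-1)[F:\Qp]$.
\end{lem}

\begin{proof}
Put $e=(n-1)[F:\Qp]$ and write $1+p^2\cO_K=(1+p^2\cO_F)\times\Gamma$. Let $\gamma_i=\exp\xi_i$, for $1\leq i\leq e$, be a $\Zp$-basis of $\Gamma$; the $\xi_i$ give a $\Qp$-basis of $K/F$. The dual of $\tau$ is finitely generated over $k\Gamma$. By Lemma \ref{lem:restrict} it is enough to show that $k\Gamma$ acts faithfully on $\tau$.

Suppose instead that $P(\gamma_1-1,\dots,\gamma_e-1)$ kills $\tau$ for a non-zero power series $P$. Let $P_m$ be obtained from $P$ by raising its coefficients to the power $p^m$. Put $t=\diag(p,1,\dots,1)$ and $u_{i,m}=t^m\gamma_i^{p^m}t^{-m}$. Raising the relation to the power $p^m$ and conjugating by $t^m$, we find that
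\[
P_m(u_{1,m}-1,\dots,u_{e,m}-1)\,\tau=0.
\]
Since $\gamma_i^{p^m}=1+p^m\xi_i+O(p^{2m})$, the $u_{i,m}$ converge to $u_i=1+\xi_i'$, where $\xi_i'$ is the part of the first column of $\xi_i$ below the diagonal. The $u_i$ lie in the unipotent radical $U\cong F^{n-1}$ of a maximal parabolic subgroup. Sending a matrix to its first column is a bijection $K\to F^n$, so $\xi\mapsto\xi'$ is a bijection $K/F\to F^{n-1}$. Hence the $u_i$ form a basis of a $\Zp$-lattice $U_0\subseteq U$.

Let $H$ be a compact open subgroup of $G$ containing $U_0$. Every vector of $\tau$ lies in a finite dimensional $H$-stable subspace. On it, $u_{i,m}$ acts as $u_i$ for large $m$, and the operators $u_i-1$ are nilpotent. Moreover each coefficient of $P_{l!}$ equals that of $P$ for large $l$. Therefore $P(u_1-1,\dots,u_e-1)$ kills $\tau$, and the annihilator $J$ of $\tau$ in $kU_0$ is non-zero.

The ideal $J$ is stable under an open subgroup of the Levi factor $\GL_{n-1}(F)$, and so is each of its finitely many minimal primes. Every such subgroup acts irreducibly on the $\Qp$-vector space $U$. By Chai's theorem the only minimal prime of $J$ is the maximal ideal. So $J$ contains $(u_1-1)^{p^s}=u_1^{p^s}-1$ for some $s$. The kernel of $\tau$ is then a normal subgroup of $G$ containing a non-trivial unipotent element. Hence it contains $\SL_n(F)$, a contradiction.
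\end{proof}

We can now prove Theorem \ref{thm:main2}, in the following more precise form. A cyclic representation always has an irreducible quotient.

\begin{prop}
Assume that $F\neq\Qp$ and let $\tau$ be an irreducible quotient of the subrepresentation of $\pi$ generated by $v$. Then $\tau$ is admissible and supersingular, and $d(\tau)=(n-1)[F:\Qp]$.
\end{prop}

\begin{proof}
Choose a field $K\subseteq M_n(F)$ of degree $n$ over $F$. By Proposition \ref{prop:adm}, $\pi$ is admissible for $\cO_K^\times$. So is its subquotient $\tau$, which is therefore admissible for $G$.

The image of $v$ in $\tau$ is non-zero and fixed by $F^\times\GL_n(\cO_F)$. By Lemma \ref{lem:relation}(2) it is killed by the spherical Hecke operators $T_1,\dots,T_{n-1}$. The mod $p$ Satake transform sends these operators to the monomials attached to the fundamental minuscule coweights \cite[Proposition 5.1]{He}, so this system of eigenvalues is supersingular. By \cite[Corollary 1.2]{He}, an irreducible admissible representation of $G$ with one supersingular system of Hecke eigenvalues is supersingular, or equivalently supercuspidal.

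Finally, $\tau$ is not a character, because $T_1$ acts on an unramified character $\chi\circ\det$ by $\chi(\varpi)\neq0$. So $\SL_n(F)$ acts non-trivially on $\tau$, and Lemma \ref{lem:faithful} gives the dimension.
\end{proof}

\end{document}
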